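\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Directional Wasserstein bounds and strong approximation under local dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
Let $W$ be a sum of bounded random vectors with a dependency graph. Under a non-degeneracy condition, we couple $W$ with a Gaussian vector of the same covariance so that, in every direction, the $L^p$ error is of the order of a single dependency neighborhood. The bound does not grow with the dimension, the number of summands or the condition number of the covariance. It follows that any finite family of linear statistics of a locally dependent field has a simultaneous Gaussian approximation, with a worst-case error given up to logarithms by the $\gamma_2$ norm of the family. In particular, for graphs of bounded degree we obtain a Koml\'os--Major--Tusn\'ady type approximation with error $O(\log^{5/2}n)$, whatever the order of summation. We show that the non-degeneracy condition cannot be dropped. The proof combines a filtering construction with a recursive use of Stein's identity.

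\section{Introduction}

Fix a norm $\|\cdot\|$ on $\R^d$ and $p\ge1$. The Wasserstein-$p$ distance between two laws is the smallest value of $(\E\|W-Z\|^p)^{1/p}$ over their couplings $(W,Z)$. In this paper $Z$ is Gaussian and $W=\sum_{i\in I}X_i$ is a sum of \emph{locally dependent} terms. This means that the terms have a dependency graph whose neighborhoods have at most $D$ elements (see Section 2.1).

The one-dimensional problem is well understood. Barbour, Karo\'nski and Ruci\'nski (1989) treated $p=1$. Fang (2019) treated $p=2$ and conjectured a bound for every integer $p$, which Liu and Austern (2023) proved. The independent case is due to Rio (2009a) and Bobkov (2018). If $|X_i|\le B$ and there is no substantial cancellation in the variance, these results couple $W$ with a normal variable at distance of order $DB$, however many terms there are. For the Euclidean norm on $\R^d$, see Zhai (2018), Bonis (2020) and Eldan, Mikulincer and Zhai (2020) in the independent case, and Fang and Koike (2023) and Zhang and Xie (2026) under local dependence. For independent summands, see also Ruan (2026) on simultaneous coordinate-wise Wasserstein bounds.

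Often one wants more: to replace the whole field by a Gaussian field in such a way that all partial sums, or the sums over all boxes, change very little. Euclidean bounds do not give this. They are of order at least $\sqrt d$, and $d$ is now comparable with the number $n$ of summands. For i.i.d.\ variables, Koml\'os, Major and Tusn\'ady (1975, 1976) approximated all partial sums within $O(\log n)$. The extensions of Berkes, Liu and Wu (2014) and Merlev\`ede and Rio (2015) use a Bernoulli shift or Markov structure along the order of summation. A dependency graph need have no relation to that order. Stein's method does not require such a relation, and Barbour (1990) and Kasprzak (2020) applied it to processes. It then gives bounds for smooth functionals, and passing to the supremum norm by smoothing loses a power of $n$; see Barbour, Ross and Zheng (2024). Chatterjee (2012) did reach $O(\log n)$ by Stein's method, for the simple random walk.

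Our main result, Theorem \ref{t1}, says that \emph{one} coupling achieves the one-dimensional error $DB$ in \emph{all} directions:
\[
\sup_{|u|=1}\big(\E|\ip{u}{W-Z}|^p\big)^{1/p}\le C(\kappa p)^{3/2}DB .
\]
Here $\kappa$ measures the cancellation in the covariance, and $C$ is absolute. The statement has the form of Banaszczyk's (1998) vector balancing theorem, in the probabilistic version of Bansal, Dadush, Garg and Lovett (2019). As in discrepancy theory, such a bound can be applied after embedding a family of statistics in a suitable Euclidean space. This gives strong approximations for partial sums in any order, for boxes in any dimension and for arbitrary set systems, all optimal up to logarithmic factors. We are not aware of an earlier strong approximation with polylogarithmic error for general dependency graphs.

To construct the coupling, we observe $W$ through Gaussian noise and build $Z$ from the innovation process. This idea is from Lehec (2013), Eldan (2013) and Eldan, Mikulincer and Zhai (2020). The error is controlled by the difference between the score of the noisy sum and a Gaussian score. We expand this difference by Stein's identity and use hypercontractivity, as in Bonis (2020) and Fang and Koike (2023). Done directly, this loses factors that grow with $n$. The new step is a recursion (Proposition \ref{p1}): in the directions that have just received additional noise, one derivative is paid for by the score at the previous noise level. Adding noise one dyadic part of the spectrum at a time makes the recursion contract. The contributions of the different scales are then martingale differences with square-summable norms.

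Section 2 states the main theorem, its applications and a conjecture. Section 3 contains the proofs. Throughout, $C$ and $c$ are positive absolute constants whose values may change, $|\cdot|$ is the Euclidean norm and $\|T\|_p=(\E|T|^p)^{1/p}$.

\section{Main results}

\subsection{A directional Wasserstein bound under local dependence}

A graph on a finite set $I$ is a \emph{dependency graph} for $\{X_i:i\in I\}$ if $\{X_i:i\in I_1\}$ and $\{X_i:i\in I_2\}$ are independent whenever $I_1$ and $I_2$ are disjoint and not joined by an edge. Let $A_i$ consist of $i$ and its neighbors. Consider random vectors $X_i\in\R^d$ with a dependency graph, such that
\[
\E X_i=0,\qquad |X_i|\le B,\qquad |A_i|\le D .
\]
Put $W=\sum_{i\in I}X_i$ and $\Sigma=\Cov(W)$. Let $\kappa\ge1$ satisfy
\begin{equation}\label{nd}
D\sum_{i\in I}\E\ip{a}{X_i}^2\le\kappa\big(\Var\ip{a}{W}+D^2B^2|a|^2\big)\qquad\text{for all }a\in\R^d .
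\end{equation}
Let $\nu$ be the least number of intervals of the form $[x,2x]$ that cover the nonzero eigenvalues of $\Sigma$.

\begin{theorem}\label{t1}
For every $p\ge2$ there is a coupling of $W$ with $Z\sim N(0,\Sigma)$ such that, for all $u\in\R^d$,
\begin{equation}\label{main}
\|\ip{u}{W-Z}\|_p\le C\kappa^{3/2}\,p\,(p\wedge\nu)^{1/2}\,DB\,|u| .
\end{equation}
\end{theorem}

\begin{remark}
The left side of \eqref{nd} is the usual upper bound for $\Var\ip aW$. The condition asks that this bound be accurate up to a factor $\kappa$, except in directions where the fluctuations are of order $DB$ anyway. It holds with $\kappa=D=1$ for independent summands and with $\kappa=D$ for uncorrelated ones. It puts no restriction on the spectrum of $\Sigma$.
\end{remark}

\begin{remark}
For $p=2$ the theorem gives $\Cov(W-Z)\le C\kappa^3D^2B^2\,\Id$. Summing over coordinates, the Euclidean Wasserstein-$p$ distance is at most $C(\kappa p)^{3/2}DB\sqrt d$. The logarithm of the number of summands, present in Zhai (2018), Eldan, Mikulincer and Zhai (2020) and Fang and Koike (2023), does not appear. Unlike the one-dimensional results quoted in the Introduction, Theorem \ref{t1} requires bounded summands.
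\end{remark}

The order $DB$ is optimal, and the theorem is false without a condition such as \eqref{nd}.

\begin{proposition}\label{p0}
\begin{enumerate}
\item[(a)] For all $D$ and $B$ there are examples with $d=\kappa=1$ and arbitrarily many summands in which every coupling has $\|W-Z\|_2\ge cDB$.
\item[(b)] For arbitrarily large $\kappa$ there are examples satisfying \eqref{nd} in which every coupling has $\sup_{|u|=1}\|\ip u{W-Z}\|_2\ge c\kappa^{1/4}DB$.
\end{enumerate}
\end{proposition}

\subsection{Applications}

\subsubsection{Families of linear statistics}

Let $\xi=(\xi_1,\dots,\xi_n)$ have centered real coordinates with $|\xi_i|\le1$, and let $\zeta$ be a centered Gaussian vector with the same covariance. We assume one of the following.
\begin{enumerate}
\item[(A)] The $\xi_i$ have a dependency graph with $|A_i|\le D$, and for some $\sigma\in(0,1]$ we have $\Var(\sum_i\theta_i\xi_i)\ge\sigma^2\sum_i\theta_i^2\,\E\xi_i^2$ for all $\theta\in\R^n$.
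\item[(B)] There are independent random elements $\varepsilon_v$ such that each $\xi_i$ is a function of $\{\varepsilon_v:v\in V_i\}$, where $|V_i|\le r$ and each $v$ lies in at most $s$ of the sets $V_i$.
\end{enumerate}
Put $\Lambda=\sigma^{-3}D^{5/2}$ under (A) and $\Lambda=r^5s^6$ under (B). Case (B) has no condition on the covariance. It covers, for example, local subgraph counts in percolation on any graph of bounded degree.

For a real $M\times n$ matrix $F$, the factorization norm is
\[
\gamma_2(F)=\min\Big\{\max_k|u_k|\,\max_i|v_i|:\ F_{ki}=\ip{u_k}{v_i}\text{ for all }k,i\Big\},
\]
where the vectors lie in a Euclidean space of any dimension. Write $|\cdot|_\infty$ for the maximum norm.

\begin{theorem}\label{t2}
Let $M\ge2$ and $p\ge1$. Under (A) or (B) there is a coupling of $\xi$ and $\zeta$ with
\begin{equation}\label{lin}
\big\|\,|F\xi-F\zeta|_\infty\big\|_p\le C\Lambda\,\gamma_2(F)\,(p+\log M)^{3/2}.
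\end{equation}
Conversely, for every $F$ there is a vector $\xi$ with independent coordinates such that, in every coupling, $|F\xi-F\zeta|_\infty\ge c\,\gamma_2(F)/\log M$ with probability at least $1/2$.
\end{theorem}

\begin{remark}
Matou\v sek, Nikolov and Talwar (2020) showed that the hereditary discrepancy of $F$ lies between $c\gamma_2(F)/\log M$ and $C\gamma_2(F)\sqrt{\log M}$. So, up to logarithms, the worst-case error of strong approximation under local dependence is the hereditary discrepancy. For instance, attach the $\xi_i$ to $n$ points of $\R^k$, $k\ge 2$, and sum over half-spaces. By the discrepancy bound of Matou\v sek (1995), the error is $O(n^{1/2-1/(2k)}\log^{5/2}n)$ for fixed $k$, $p$ and $\Lambda$. The use of discrepancy for lower bounds in strong approximation goes back to Beck (1985).
\end{remark}

\subsubsection{Partial sums and $m$-dependent fields}

Let $t_1,\dots,t_n$ be arbitrary points of $\R^k$, $n\ge2$. Inequalities between points are understood coordinatewise.

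\begin{corollary}\label{c1}
Under (A) or (B), for every $p\ge1$ there is a coupling with
\[
\Big\|\sup_{t\in\R^k}\Big|\sum_{i:\,t_i\le t}\xi_i-\sum_{i:\,t_i\le t}\zeta_i\Big|\,\Big\|_p\le C_k\,\Lambda\,(\log n)^k\,(p+\log n)^{3/2},
\]
where $C_k$ depends only on $k$.
\end{corollary}

\begin{remark}
With $k=1$ and $t_i=i$, all partial sums are approximated within $O(\log^{5/2}n)$, for any labeling of the vertices of the graph. For i.i.d.\ non-Gaussian summands the optimal order is $\log n$.

The corollary also applies to bounded $m$-dependent fields on $\mathbb Z^k$. Condition (A) holds if the field is stationary with a strictly positive spectral density, and (B) holds for every block factor of an independent field. The approximating field has the same covariance as the original one, and is not a Brownian sheet in general. For other strong approximations of dependent fields, see Berkes and Morrow (1981) and Bonnerjee and Karmakar (2026).
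\end{remark}

\subsubsection{U-statistics}

Theorem \ref{t1} is also useful when $D$ grows. Let $\varepsilon_1,\dots,\varepsilon_n$ be i.i.d., and let $h$ be a symmetric $\R^d$-valued kernel of order $m\le n$ with $|h|\le b$ and $\E h(\varepsilon_1,\dots,\varepsilon_m)=0$. Put $g(x)=\E h(x,\varepsilon_2,\dots,\varepsilon_m)$ and
\[
W_n=\sqrt n\binom nm^{-1}\sum_{i_1<\dots<i_m}h(\varepsilon_{i_1},\dots,\varepsilon_{i_m}).
\]

\begin{corollary}\label{c2}
Suppose that $\kappa\ge1$ and $\Cov h(\varepsilon_1,\dots,\varepsilon_m)\le\kappa\Cov g(\varepsilon_1)$. For every $p\ge2$ there is a coupling of $W_n$ with $Z_n\sim N(0,\Cov W_n)$ such that
\[
\sup_{|u|=1}\|\ip u{W_n-Z_n}\|_p\le C(\kappa p)^{3/2}\frac{m^2b}{\sqrt n}.
\]
\end{corollary}

\subsection{Conjecture on the optimal exponents}

We do not expect the powers of $p$ and $\log n$ above to be the best possible in general. We have not proved either of the following statements.

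\begin{conjecture}\label{con}
(a) The factor $(p\wedge\nu)^{1/2}$ can be removed from \eqref{main}. (b) For $k=1$ and fixed $p$ and $\Lambda$, the bound in Corollary \ref{c1} can be replaced by $O(\log n)$.
\end{conjecture}

\begin{remark}
Theorem \ref{t1} proves (a) when $\nu$ is bounded, for example when $\Sigma$ is a multiple of the identity. Linear growth in $p$ is necessary. Indeed, for bounded i.i.d.\ real summands with nonzero third moment, the limit of the optimal $L^p$ error is of order $p$; see Jirak (2026, Theorem 2.13).
\end{remark}

\section{Proofs}

\subsection{Preliminaries}

Tensors in $(\R^d)^{\otimes k}$ carry the Euclidean (Hilbert--Schmidt) inner product. The operator norm of a matrix is $\|\cdot\|_\op$. Throughout Sections 3.1 and 3.2, $p\ge2$ and $p'=p/(p-1)$. We start with two moment inequalities.

\begin{lemma}\label{l1}
\begin{enumerate}
\item[(a)] Real martingale differences $d_j$ satisfy $\|\sum_jd_j\|_p^2\le(p-1)\sum_j\|d_j\|_p^2$.
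\item[(b)] Let $\eta_\alpha$ be finitely many centered random vectors in a Euclidean space, with $|\eta_\alpha|\le b$. Suppose they have a dependency graph of maximal degree less than an integer $\Delta$. Then
\[
\Big\|\sum_\alpha\eta_\alpha\Big\|_p\le C\Big(p\Delta\sum_\alpha\E|\eta_\alpha|^2\Big)^{1/2}+Cp\Delta b .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is in Rio (2009b). For independent vectors, that is, for $\Delta=1$, part (b) follows from Theorem 4.1 of Pinelis (1994). In general, following Janson (2004), color the graph properly with $\Delta$ colors. The vectors in each color class are independent. Add the bounds for the classes and apply the Cauchy--Schwarz inequality.
\end{proof}

The next lemma bounds the cost of moving derivatives onto Gaussian noise.

\begin{lemma}\label{l2}
Let $\chi$ be a standard Gaussian vector in a subspace $E\subset\R^d$. Let $V\in\R^d$ and $T\in E^{\otimes k}$ be random, with $(V,T)$ independent of $\chi$ and $\|T\|_p<\infty$. For $t>0$, $Y=V+\sqrt t\chi$ and $g\in C_c^\infty(\R^d)$,
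\[
\big|\E\ip{T}{\nabla^kg(Y)}\big|\le\sqrt{k!}\,(p/t)^{k/2}\,\|T\|_p\,\|g(Y)\|_{p'} .
\]
\end{lemma}

\begin{proof}
Gaussian integration by parts turns the expectation into $t^{-k/2}\E[\ip T{\mathcal H_k(\chi)}g(Y)]$, where $\mathcal H_k$ is the Hermite tensor of order $k$. For fixed $T$, the variable $\ip T{\mathcal H_k(\chi)}$ lies in the $k$th Wiener chaos and has second moment at most $k!\,|T|^2$. By hypercontractivity (Janson, 1997, Theorem 5.10), its $L^p$ norm is at most $(p-1)^{k/2}\sqrt{k!}\,|T|$. Now use H\"older's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

There are four steps. We bound the tensors that appear in Stein's identity, derive the recursion, construct the coupling for a general sequence of noise levels, and finally choose these levels.

We may assume that $\Sigma\ne0$. Projecting each $X_i$ onto the range of $\Sigma$ does not change $W$ and preserves the hypotheses on that subspace. So we may assume that $\Sigma$ is invertible. By scaling, we assume that $DB=1$.

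Let $K\ge\sqrt p$ be a number to be chosen in the last step; the constants do not depend on it. Put
\[
H=(\Sigma+K^2\Id)^{1/2},\qquad\delta_i=\sum_{j\in A_i}X_j .
\]
Then $|\delta_i|\le1$, and $X_i$ is independent of $W-\delta_i$. By \eqref{nd} and the Cauchy--Schwarz inequality, for all $a$,
\begin{equation}\label{second}
\sum_i\E\ip a{X_i}^2\le\frac\kappa D|Ha|^2,\qquad\sum_i\E\ip a{\delta_i}^2\le\kappa D|Ha|^2 .
\end{equation}
The matrices $R$, $\Pi$, $P$ and $Q$ below are all functions of $\Sigma$. They are therefore symmetric and commute with each other and with $H$.

\subsubsection{Bounds for the Stein tensors}

For $a\in\R^d$ and $k\ge0$, let $T_k=\sum_i\ip a{X_i}\,\delta_i^{\otimes k}$. Thus $T_0=\ip aW$, and $\E T_1=\sum_i\E\ip a{X_i}W=\Sigma a$.

\begin{lemma}\label{l3}
\begin{enumerate}
\item[(a)] For $k\ge0$, $\|T_k-\E T_k\|_p\le C(k+1)^2\sqrt{\kappa p}\,|Ha|$.
\item[(b)] Let $G_1,\dots,G_k$ be symmetric matrices, with $\|G_j\|_\op\le1$ for all $j\ne l$. Then
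\[
|(G_1\otimes\dots\otimes G_k)\E T_k|\le\kappa\,\|G_lH\|_\op\,|Ha| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The tensor $T_k$ is the sum of $\ip a{X_i}X_{j_1}\otimes\dots\otimes X_{j_k}$ over all tuples $(i,j_1,\dots,j_k)$ with $j_1,\dots,j_k\in A_i$. Join two tuples if an entry of one equals or is adjacent to an entry of the other. This is a dependency graph for the terms. Each index occurs in at most $(k+1)D^k$ tuples, so the maximal degree is less than $\Delta=(k+1)^2D^{k+1}$.

After centering, each term has norm at most $2|a|D^{-k-1}$. By \eqref{second}, the second moments of the terms add up to at most $\kappa D^{-k-1}|Ha|^2$. Lemma \ref{l1}(b) now gives the bound $C(k+1)\sqrt{\kappa p}\,|Ha|+C(k+1)^2p|a|$. Finally, $\sqrt p\,|a|\le K|a|\le|Ha|$.

(b) By symmetry, take $l=1$. Write a unit tensor as $\Gamma=\sum_\alpha\Gamma_\alpha\otimes\mathbf e_\alpha$, where $(\mathbf e_\alpha)$ is an orthonormal basis of $(\R^d)^{\otimes(k-1)}$ and $\sum_\alpha|\Gamma_\alpha|^2=1$. Since $|G_j\delta_i|\le1$ for $j\ge2$, \eqref{second} gives
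\[
\sum_i\E\ip\Gamma{G_1\delta_i\otimes\dots\otimes G_k\delta_i}^2\le\sum_\alpha\sum_i\E\ip{G_1\Gamma_\alpha}{\delta_i}^2\le\kappa D\|G_1H\|_\op^2 .
\]
By the Cauchy--Schwarz inequality and the first bound in \eqref{second}, the inner product of $\Gamma$ with $(G_1\otimes\dots\otimes G_k)\E T_k$ is at most $\kappa\|G_1H\|_\op|Ha|$.
\end{proof}

\subsubsection{A recursion for the score}

For $R\ge K^2\Id$, let $N_R\sim N(0,R)$ be independent of the $X_i$. Define
\[
Y_R=W+N_R,\qquad\rho_R=\E\big[W-\Sigma R^{-1}N_R\,\big|\,Y_R\big],\qquad e(R)=\sup_{a\ne0}\frac{\|\ip a{\rho_R}\|_p}{|Ha|}.
\]
Clearly $e(R)<\infty$. The vector $y_R=\E[R^{-1}N_R\mid Y_R]$ is minus the score of $Y_R$. Since $(\Sigma+R)R^{-1}N_R=Y_R-(W-\Sigma R^{-1}N_R)$, we have
\[
y_R=(\Sigma+R)^{-1}(Y_R-\rho_R).
\]
So $\rho_R$ measures the departure of the score from the Gaussian one.

Given $b\in\R^d$, put $a'=(\Sigma+R)^{-1}b$. As $\Sigma+R\ge H^2$, both $|Ha'|$ and $|R^{1/2}a'|$ are at most $|H^{-1}b|$. We have $\ip b{y_R}=\ip{a'}{W+N_R-\rho_R}$, so Lemma \ref{l3}(a) with $k=0$ yields
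\begin{equation}\label{score}
\|\ip b{y_R}\|_p\le\big(C\sqrt{\kappa p}+e(R)\big)|H^{-1}b| .
\end{equation}

\begin{proposition}\label{p1}
There is an absolute constant $C_1\ge1$ with the following property. If $t\ge K^2$, $R\ge t\,\Id$ and $\Pi$ is a spectral projection of $\Sigma$, then
\[
e(R+t\Pi)\le C_1\Big(\frac{\kappa^{3/2}p}{\sqrt t}+\frac{\kappa p}{t}\|(\Id-\Pi)H\|_\op+\kappa\sqrt{\frac pt}\;e(R)\Big).
\]
If $\Pi=0$, the last term can be omitted.
\end{proposition}

\begin{proof}
Put $R'=R+t\Pi$. Realize $N_{R'}=N_R+\sqrt t\chi$, where $\chi$ is a standard Gaussian vector in the range of $\Pi$, independent of $N_R$ and the $X_i$. Write $Y'=Y_{R'}$. Fix $a$ with $|Ha|=1$ and $g\in C_c^\infty(\R^d)$ with $\|g(Y')\|_{p'}\le1$. By duality, it suffices to bound $\E\ip a{\rho_{R'}}g(Y')$.

Let $G(x)=\E g(x+N_{R'})$. Since $R'\ge t\,\Id$, the vector $N_{R'}$ is distributed as the sum of an $N(0,t\,\Id)$ vector and an independent Gaussian vector. Hence Lemma \ref{l2} can be applied to this noise with $E=\R^d$. With exponent $2$, it gives $|\nabla^kG|\le\sqrt{k!}\,(2/t)^{k/2}\sup|g|$. So the Taylor series of $G$ converges uniformly for increments of norm at most $1$.

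By independence, $\E\ip a{X_i}G(W-\delta_i)=0$. This gives Stein's identity
\[
\E\ip aWG(W)=\sum_i\E\ip a{X_i}\big(G(W)-G(W-\delta_i)\big)=\sum_{k\ge1}\frac{(-1)^{k-1}}{k!}\E\ip{T_k}{\nabla^kg(Y')}.
\]
Gaussian integration by parts gives
\[
\E\ip a{\Sigma R'^{-1}N_{R'}}g(Y')=\E\ip{\Sigma a}{\nabla g(Y')}=\E\ip{\E T_1}{\nabla g(Y')}.
\]
Subtract these identities and put $U_k=\Pi^{\otimes k}\E T_k$. Then $|\E\ip a{\rho_{R'}}g(Y')|\le I_1+I_2+I_3$, where
\begin{align*}
I_1&=\sum_{k\ge1}\frac1{k!}\big|\E\ip{T_k-\E T_k}{\nabla^kg(Y')}\big|,\\
I_2&=\sum_{k\ge2}\frac1{k!}\big|\E\ip{\E T_k-U_k}{\nabla^kg(Y')}\big|,\\
I_3&=\sum_{k\ge2}\frac1{k!}\big|\E\ip{U_k}{\nabla^kg(Y')}\big|.
\end{align*}

By Lemmas \ref{l2} and \ref{l3}(a), and since $p/t\le1$,
\[
I_1\le C\sqrt{\kappa p}\sum_{k\ge1}\frac{(k+1)^2}{\sqrt{k!}}\Big(\frac pt\Big)^{k/2}\le\frac{C\sqrt\kappa\,p}{\sqrt t}.
\]

For $I_2$, write $\Id^{\otimes k}-\Pi^{\otimes k}=\sum_{l=1}^k\Pi^{\otimes(l-1)}\otimes(\Id-\Pi)\otimes\Id^{\otimes(k-l)}$. Lemma \ref{l3}(b) gives $|\E T_k-U_k|\le k\kappa\|(\Id-\Pi)H\|_\op$. By Lemma \ref{l2},
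\[
I_2\le\kappa\|(\Id-\Pi)H\|_\op\sum_{k\ge2}\frac k{\sqrt{k!}}\Big(\frac pt\Big)^{k/2}\le\frac{C\kappa p}t\|(\Id-\Pi)H\|_\op .
\]

If $\Pi=0$, then $I_3=0$. Otherwise write $U_k=\sum_\alpha U_{k\alpha}\otimes\mathbf e_\alpha$, where $(\mathbf e_\alpha)$ is an orthonormal basis of the $(k-1)$st tensor power of the range of $\Pi$. Integrate by parts once with respect to $N_R$, and then condition on $(Y_R,\chi)$, of which $Y'$ is a function. This gives
\[
\E\ip{U_k}{\nabla^kg(Y')}=\E\ip{\widetilde U_k}{\nabla^{k-1}g(Y')},\qquad\widetilde U_k=\sum_\alpha\ip{U_{k\alpha}}{y_R}\,\mathbf e_\alpha .
\]
Lemma \ref{l3}(b), with $G_1=H^{-1}\Pi$ and $G_2=\dots=G_k=\Pi$, shows that $\sum_\alpha|H^{-1}U_{k\alpha}|^2\le\kappa^2$. By the triangle inequality in $L^{p/2}$ and \eqref{score},
\[
\|\widetilde U_k\|_p\le\Big(\sum_\alpha\|\ip{U_{k\alpha}}{y_R}\|_p^2\Big)^{1/2}\le\kappa\big(C\sqrt{\kappa p}+e(R)\big).
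\]
The pair $(Y_R,\widetilde U_k)$ is independent of $\chi$, and $Y'=Y_R+\sqrt t\chi$. So Lemma \ref{l2} applies with $E$ equal to the range of $\Pi$, and
\[
I_3\le\kappa\big(C\sqrt{\kappa p}+e(R)\big)\sum_{k\ge2}\frac{\sqrt{(k-1)!}}{k!}\Big(\frac pt\Big)^{(k-1)/2}\le C\kappa\sqrt{\frac pt}\big(\sqrt{\kappa p}+e(R)\big).
\]
Adding the three bounds completes the proof.
\end{proof}

\subsubsection{Construction of the coupling}

\begin{proposition}\label{p2}
Let $R_{j_0}\ge R_{j_0+1}\ge\dots\ge R_J=K^2\Id$ be functions of $\Sigma$. Put $P_j=R_j(\Sigma+R_j)^{-1}$ and $P_{j_0-1}=\Id$. There is a coupling of $W$ with $Z\sim N(0,\Sigma)$ such that, for every $u$,
\[
\ip u{W-Z}=d_*+\sum_{j=j_0}^Jd_j,
\]
where the $d_j$ are martingale differences and
\[
\|d_*\|_p\le CK\sqrt{\kappa p}\,|u|,\qquad\|d_j\|_p\le4\,e(R_j)\,|H(P_{j-1}-P_J)u| .
\]
\end{proposition}

\begin{proof}
Extend $P_s$ to $s\in[j_0-1,J]$ by linear interpolation. It is positive definite and nonincreasing. Define $Q_s$ by $P_s=(\Id+\Sigma Q_s)^{-1}$. Then $Q_s$ is nondecreasing and piecewise smooth, with
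\[
Q_{j_0-1}=0,\qquad Q_j=R_j^{-1}\quad(j_0\le j\le J),\qquad\dot P_s=-\Sigma P_s^2\dot Q_s .
\]
All processes and integrals below start at time $j_0-1$.

Let $\beta$ be a standard Brownian motion in $\R^d$, independent of $W$. Let $(\mathcal G_s)$ be the filtration generated by the observation process $O_s=\beta_s+\int^s\dot Q_r^{1/2}W\,dr$. Put
\[
w_s=\int^s\dot Q_r^{1/2}d\beta_r,\qquad\theta_s=\int^s\dot Q_r^{1/2}dO_r=Q_sW+w_s,\qquad\widehat W_s=\E[W\mid\mathcal G_s],
\]
and
\begin{equation}\label{rho}
\rho_s=\E[W-\Sigma w_s\mid\mathcal G_s]=P_s^{-1}\widehat W_s-\Sigma\theta_s .
\end{equation}
The increments of $w$ after time $s$ are centered and independent of $\mathcal G_s$. Hence $\rho_s$ is a martingale, and $\rho_{j_0-1}=\E W=0$.

Given $W=x$, the law of $O$ up to time $s$ has density $\exp(\ip x{\theta_s}-\frac12\ip x{Q_sx})$ with respect to Wiener measure. By Bayes' formula, $\widehat W_s$ is a function of $\theta_s$. At an integer time $j\ge j_0$ we have $R_j\theta_j=W+R_jw_j$, where $R_jw_j\sim N(0,R_j)$ is independent of $W$. Therefore $\rho_j$ has the law of $\rho_{R_j}$. By the martingale property,
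\begin{equation}\label{rhobound}
\|\ip b{\rho_s}\|_p\le e(R_j)|Hb|\qquad\text{for all }s\le j\text{ and }b\in\R^d .
\end{equation}

The innovation process $\widehat\beta_s=O_s-\int^s\dot Q_r^{1/2}\widehat W_r\,dr$ is a continuous $(\mathcal G_s)$-martingale with the same quadratic variation as $\beta$. It is therefore a Brownian motion. Let $\chi\sim N(0,\Id)$ be independent of everything else, and define
\[
Z=\int^J\Sigma P_s\dot Q_s^{1/2}\,d\widehat\beta_s+(\Sigma P_J)^{1/2}\chi .
\]
The integrand is deterministic, and $\int^J\Sigma^2P_s^2\dot Q_s\,ds=\Sigma(\Id-P_J)$. Thus $Z\sim N(0,\Sigma)$.

Using $d\theta_s=\dot Q_s\widehat W_s\,ds+\dot Q_s^{1/2}d\widehat\beta_s$ and \eqref{rho}, we get
\begin{align*}
d(\Sigma P_s\theta_s)&=\Sigma P_s\dot Q_s(\widehat W_s-\Sigma P_s\theta_s)\,ds+\Sigma P_s\dot Q_s^{1/2}d\widehat\beta_s\\
&=-\dot P_s\rho_s\,ds+\Sigma P_s\dot Q_s^{1/2}d\widehat\beta_s .
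\end{align*}
Also $W-\Sigma P_J\theta_J=P_J(W-\Sigma w_J)$. Consequently
\begin{equation}\label{diff}
W-Z=P_JW-\Sigma P_Jw_J-(\Sigma P_J)^{1/2}\chi+\sum_{j=j_0}^J(P_{j-1}-P_j)\int_{j-1}^j\rho_s\,ds .
\end{equation}

Let $d_*$ be the inner product of $u$ with the first three terms. We have $P_J=K^2H^{-2}$, so $|HP_Ju|\le K|u|$ and $\|\Sigma P_J\|_\op\le K^2$. Moreover $w_J\sim N(0,K^{-2}\Id)$. The bound on $d_*$ follows from Lemma \ref{l3}(a) with $k=0$.

By summation by parts, the inner product of $u$ with the sum in \eqref{diff} equals $\sum_jd_j$, where
\[
d_j=\int_{j-1}^j\ip{(P_{j-1}-P_j)u}{\rho_s-\rho_{j-1}}\,ds+\ip{(P_j-P_J)u}{\rho_j-\rho_{j-1}} .
\]
These are martingale differences for $(\mathcal G_j)$. Both $P_{j-1}-P_j$ and $P_j-P_J$ lie between $0$ and $P_{j-1}-P_J$, and all these matrices commute with $H$. The bound on $d_j$ now follows from \eqref{rhobound}.
\end{proof}

\subsubsection{Choice of the noise levels and the final bound}

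Take $K=4C_1\kappa\sqrt p$. The coefficient of $e(R)$ in Proposition \ref{p1} is then at most $1/4$. Choose an integer $J\ge1$ with $\|H\|_\op<2^JK$. For $0\le j\le J$, let $\Pi_j$ be the spectral projection of $H$ for the interval $[2^jK,\infty)$. Thus $\Pi_0=\Id$ and $\Pi_J=0$. Put $j_0=-2J$, $R_J=K^2\Id$, and
\[
R_j=\begin{cases}R_{j+1}+K^2\Pi_j,&0\le j<J,\\ R_{j+1}+2^{-j}K^2\Id,&-2J\le j<0.\end{cases}
\]
In words, we first add noise to the directions of large variance, taking in one more dyadic scale at each step. After that we add isotropic noise, doubling its variance at each step.

For $0\le l<J$, let $E_l$ be the range of $\Pi_l-\Pi_{l+1}$. On $E_l$, the eigenvalues of $H$ lie in $[2^lK,2^{l+1}K)$, and $R_j$ acts as the scalar
\begin{equation}\label{R}
K^2\big(1+(l-j+1)_+\big)\quad\text{if }j\ge0,\qquad K^2\big(l+2^{1-j}\big)\quad\text{if }j\le0 .
\end{equation}

Put $b_j=2^j$ for $j\ge0$ and $b_j=2^{j/2}$ for $j<0$. We apply Proposition \ref{p1} at each step. For $0\le j\le J$ we use $t=K^2$ and $\Pi=\Pi_j$, so that $\|(\Id-\Pi)H\|_\op\le2^jK$. For $j<0$ we use $t=2^{-j}K^2$ and $\Pi=\Id$; here $R_{j+1}\ge t\,\Id$ by \eqref{R}. In both cases
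\[
e(R_j)\le2C_1\kappa^{3/2}pK^{-1}b_j+\tfrac14e(R_{j+1}),
\]
where the last term is absent for $j=J$. Since $b_{j+1}\le2b_j$, downward induction gives
\begin{equation}\label{e}
e(R_j)\le4C_1\kappa^{3/2}pK^{-1}b_j .
\end{equation}

Next we bound the weights. We have $0\le P_{j-1}-P_J\le\Id$, and for $j>j_0$,
\[
P_{j-1}-P_J=\Sigma(\Sigma+R_{j-1})^{-1}(R_{j-1}-K^2\Id)H^{-2}\le(R_{j-1}-K^2\Id)H^{-2}.
\]
Together with \eqref{R}, this shows that the operator norm of $K^{-1}b_jH(P_{j-1}-P_J)$ on $E_l$ is at most
\[
\varphi_{jl}=\begin{cases}2^{j-l}(l-j+2)_+,&j\ge1,\\ 2^{j/2}+4\cdot2^{-|l+j/2|},&j\le0.\end{cases}
\]
Indeed, for $j_0<j\le0$ the norm is at most $2^{j/2}\min\{2^{l+1},(l+2^{2-j})2^{-l}\}$, and for $j=j_0$ it is at most $2^{l+1-J}$. Note that $\sum_j\varphi_{jl}\le C$ uniformly in $l$. Hence also $\sum_j\varphi_{jl}^2\le C$.

Let $u_l$ be the projection of $u$ onto $E_l$. Proposition \ref{p2} and \eqref{e} give
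\[
\|d_*\|_p\le C\kappa^{3/2}p|u|,\qquad\|d_j\|_p\le C\kappa^{3/2}p\Big(\sum_l\varphi_{jl}^2|u_l|^2\Big)^{1/2}.
\]
By Lemma \ref{l1}(a),
\[
\Big\|\sum_jd_j\Big\|_p\le C\kappa^{3/2}p^{3/2}\Big(\sum_l|u_l|^2\sum_j\varphi_{jl}^2\Big)^{1/2}\le C\kappa^{3/2}p^{3/2}|u| .
\]
On the other hand, at most $2\nu$ of the spaces $E_l$ are nonzero. So the triangle inequality gives
\[
\Big\|\sum_jd_j\Big\|_p\le C\kappa^{3/2}p\sum_l|u_l|\le C\kappa^{3/2}p\sqrt\nu\,|u| .
\]
The coupling does not depend on $u$, and \eqref{main} follows. \qed

\subsection{Proof of Proposition \ref{p0}}

(a) Let $\varepsilon_1,\dots,\varepsilon_n$ be independent uniform signs, and let the summands consist of $D$ copies of each $B\varepsilon_j$. Then \eqref{nd} holds with $\kappa=1$. The variable $W/(DB)$ is an integer, while the mean distance from $Z/(DB)\sim N(0,n)$ to the integers is at least $c$.

(b) Let $L\ge2$ and $m=L^2$. Let $\varepsilon_{\alpha i}$, for $\alpha\le L$ and $i\le m$, be independent uniform signs. In $\R^{L+1}$, with standard basis $\mathbf e_0,\dots,\mathbf e_L$, put
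\[
X_{\alpha ij}=m^{-1}\big(\mathbf 1_{\{i\ne j\}}\varepsilon_{\alpha i}\varepsilon_{\alpha j}\,\mathbf e_0+\varepsilon_{\alpha i}\,\mathbf e_\alpha\big),\qquad\alpha\le L,\ i,j\le m .
\]
We may take $D=4m$ and $B=\sqrt2/m$. The sum is $W=(q(U),U)$, where $U_\alpha=\sum_i\varepsilon_{\alpha i}$ and $q(x)=\sum_\alpha(x_\alpha^2/m-1)$. Direct computation gives
\begin{align*}
\Sigma&=\operatorname{diag}\big(2L(m-1)/m,\,m,\dots,m\big),\\
D\sum_{\alpha,i,j}\Cov X_{\alpha ij}&=\operatorname{diag}\big(4L(m-1),\,4m,\dots,4m\big).
\end{align*}
So \eqref{nd} holds with $\kappa=2m$.

Let $Z=(V',U')$ be coupled with $W$, and put $\eta=\sup_{|u|=1}\|\ip u{W-Z}\|_2$. Then
\[
\E|V'-q(U')|\le\eta+\frac1m\sum_\alpha\|U_\alpha-U'_\alpha\|_2\|U_\alpha+U'_\alpha\|_2\le\eta+\frac{2L\eta}{\sqrt m}=3\eta .
\]
But $q(U')$ is centered and independent of $V'$. By Jensen's inequality, the left side is at least $\E|V'|\ge c\sqrt L$. Since $DB=4\sqrt2$ and $\kappa=2L^2$, the claim follows. \qed

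\subsection{Proof of Theorem \ref{t2}}

Take an optimal factorization $F_{ki}=\ip{u_k}{v_i}$ with $|v_i|\le1$ and $|u_k|\le\gamma_2(F)$. Put $X_i=\xi_iv_i$ and $W=\sum_iX_i$, so that $(F\xi)_k=\ip{u_k}W$. Under (A), condition \eqref{nd} holds with $B=1$ and $\kappa=D/\sigma^2$.

Under (B) we decompose $W$ differently. Order the finitely many indices $v$ that occur, and let
\[
X'_v=\E[W\mid\varepsilon_w,w\le v]-\E[W\mid\varepsilon_w,w<v] .
\]
Then $W=\sum_vX'_v$. Only those $X_i$ with $v\in V_i$ contribute to $X'_v$. Hence $|X'_v|\le2s$, and $X'_v$ is a function of the $\varepsilon_w$ with $w$ in the set $V'_v=\bigcup\{V_i:v\in V_i\}$. This set has at most $rs$ elements, and $w\in V'_v$ if and only if $v\in V'_w$. Joining $v$ and $v'$ when $V'_v\cap V'_{v'}\ne\emptyset$ therefore gives a dependency graph with $D=(rs)^2$. The $X'_v$ are martingale differences, so $\sum_v\Cov X'_v=\Sigma$. Thus \eqref{nd} holds with $\kappa=D$ and $B=2s$.

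In both cases $\kappa^{3/2}DB\le2\Lambda$. Apply Theorem \ref{t1} with exponent $q=\max\{2,p,\log M\}$. The Gaussian vector $Z$ has the law of $\sum_i\zeta_iv_i$. Using conditional distributions, we extend the coupling to one of $\xi$ and $\zeta$ in which $W=\sum_i\xi_iv_i$ and $Z=\sum_i\zeta_iv_i$. Then
\[
\big\|\,|F\xi-F\zeta|_\infty\big\|_p\le M^{1/q}\max_k\|\ip{u_k}{W-Z}\|_q\le C\Lambda\gamma_2(F)q^{3/2},
\]
which proves \eqref{lin}.

For the converse, assume $F\ne0$. Matou\v sek, Nikolov and Talwar (2020) proved that $F$ has a square submatrix $G$, of some order $k$, with
\[
\lambda:=|\det G|^{1/k}\ge c\,\gamma_2(F)/\log M .
\]
We use a volume argument in the manner of Lov\'asz, Spencer and Vesztergombi (1986). Let $\xi_i$ be independent uniform signs for the columns of $G$, and let $\xi_i=0$ otherwise. Regard $\xi$ and $\zeta$ as vectors in $\R^k$. Then $G\xi$ takes at most $2^k$ values, and $G\zeta$ has density at most $(2\pi)^{-k/2}\lambda^{-k}$. In any coupling,
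\[
\mathbb P\big(|G\xi-G\zeta|_\infty\le\lambda/4\big)\le2^k(\lambda/2)^k(2\pi)^{-k/2}\lambda^{-k}\le1/2 .
\]
Since $|F\xi-F\zeta|_\infty\ge|G\xi-G\zeta|_\infty$, this completes the proof. \qed

\subsection{Proof of Corollary \ref{c1}}

Let the rows of $F$ be the indicators of the distinct sets $\{i:t_i\le t\}$. There are at most $(n+1)^k$ of them.

For $k=1$, list the indices in increasing order of $t_i$, so that each set is an initial segment. Let $v_i$ be the indicator vector of the dyadic intervals of length at most $n$ that contain $i$. For an initial segment, let $u$ be the indicator vector of the dyadic intervals in its binary decomposition. Then $\ip u{v_i}$ equals $1$ if $i$ is in the segment and $0$ otherwise. Both $|u|^2$ and $|v_i|^2$ are at most $1+\log_2n$.

For general $k$, take tensor products of these vectors over the $k$ coordinates. This gives $\gamma_2(F)\le(1+\log_2n)^k$, and Theorem \ref{t2} applies. \qed

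\subsection{Proof of Corollary \ref{c2}}

Index the summands by the $m$-element subsets of $\{1,\dots,n\}$, and join two subsets when they intersect. We may take
\[
D=m\binom{n-1}{m-1}=\frac{m^2}n\binom nm,\qquad B=b\sqrt n\binom nm^{-1},
\]
so that $DB=m^2b/\sqrt n$. The left side of \eqref{nd} equals $m^2\E\ip a{h(\varepsilon_1,\dots,\varepsilon_m)}^2$. The variance inequality of Hoeffding (1948) gives $\Var\ip a{W_n}\ge m^2\E\ip a{g(\varepsilon_1)}^2$. Hence \eqref{nd} holds with the given $\kappa$, and Theorem \ref{t1} applies. \qed

\section*{References}
\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item Banaszczyk, W. (1998). Balancing vectors and Gaussian measures of $n$-dimensional convex bodies. \emph{Random Structures Algorithms} 12, 351--360.
\item Bansal, N., Dadush, D., Garg, S. and Lovett, S. (2019). The Gram--Schmidt walk: a cure for the Banaszczyk blues. \emph{Theory Comput.} 15.
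\item Barbour, A. D. (1990). Stein's method for diffusion approximations. \emph{Probab. Theory Related Fields} 84, 297--322.
\item Barbour, A. D., Karo\'nski, M. and Ruci\'nski, A. (1989). A central limit theorem for decomposable random variables with applications to random graphs. \emph{J. Combin. Theory Ser. B} 47, 125--145.
\item Barbour, A. D., Ross, N. and Zheng, G. (2024). Stein's method, smoothing and functional approximation. \emph{Electron. J. Probab.} 29.
\item Beck, J. (1985). Lower bounds on the approximation of the multivariate empirical process. \emph{Z. Wahrsch. Verw. Gebiete} 70, 289--306.
\item Berkes, I., Liu, W. and Wu, W. B. (2014). Koml\'os--Major--Tusn\'ady approximation under dependence. \emph{Ann. Probab.} 42, 794--817.
\item Berkes, I. and Morrow, G. J. (1981). Strong invariance principles for mixing random fields. \emph{Z. Wahrsch. Verw. Gebiete} 57, 15--37.
\item Bobkov, S. G. (2018). Berry--Esseen bounds and Edgeworth expansions in the central limit theorem for transport distances. \emph{Probab. Theory Related Fields} 170, 229--262.
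\item Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178, 827--860.
\item Bonnerjee, S. and Karmakar, S. (2026). Strong approximations for dependent random fields. arXiv:2610.38202.
\item Chatterjee, S. (2012). A new approach to strong embeddings. \emph{Probab. Theory Related Fields} 152, 231--264.
\item Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 532--569.
\item Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48, 2494--2524.
\item Fang, X. (2019). Wasserstein-2 bounds in normal approximation under local dependence. \emph{Electron. J. Probab.} 24. arXiv:1807.05741.
\item Fang, X. and Koike, Y. (2023). From $p$-Wasserstein bounds to moderate deviations. \emph{Electron. J. Probab.} 28. arXiv:2205.13307.
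\item Hoeffding, W. (1948). A class of statistics with asymptotically normal distribution. \emph{Ann. Math. Statist.} 19, 293--325.
\item Janson, S. (1997). \emph{Gaussian Hilbert Spaces}. Cambridge University Press.
\item Janson, S. (2004). Large deviations for sums of partly dependent random variables. \emph{Random Structures Algorithms} 24, 234--248.
\item Jirak, M. (2026). Optimal Cram\'er-type moderate deviation principles, optimal transport and weak dependence. arXiv:2612.02925.
\item Kasprzak, M. J. (2020). Stein's method for multivariate Brownian approximations of sums under dependence. \emph{Stochastic Process. Appl.} 130, 4927--4967.
\item Koml\'os, J., Major, P. and Tusn\'ady, G. (1975, 1976). An approximation of partial sums of independent RV's, and the sample DF. I, II. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131; 34, 33--58.
\item Lehec, J. (2013). Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 49, 885--899.
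\item Liu, T. and Austern, M. (2023). Wasserstein-$p$ bounds in the central limit theorem under local dependence. \emph{Electron. J. Probab.} 28. arXiv:2307.04188.
\item Lov\'asz, L., Spencer, J. and Vesztergombi, K. (1986). Discrepancy of set-systems and matrices. \emph{European J. Combin.} 7, 151--160.
\item Matou\v sek, J. (1995). Tight upper bounds for the discrepancy of half-spaces. \emph{Discrete Comput. Geom.} 13, 593--601.
\item Matou\v sek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and hereditary discrepancy. \emph{Int. Math. Res. Not.} 2020, 751--780.
\item Merlev\`ede, F. and Rio, E. (2015). Strong approximation for additive functionals of geometrically ergodic Markov chains. \emph{Electron. J. Probab.} 20.
\item Pinelis, I. (1994). Optimum bounds for the distributions of martingales in Banach spaces. \emph{Ann. Probab.} 22, 1679--1706.
\item Rio, E. (2009a). Upper bounds for minimal distances in the central limit theorem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45, 802--817.
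\item Rio, E. (2009b). Moment inequalities for sums of dependent random variables under projective conditions. \emph{J. Theoret. Probab.} 22, 146--163.
\item Ruan, Y. (2026). Simultaneous coordinate-wise Wasserstein central limit theorem in high dimensions. arXiv:2611.33258.
\item Zhai, A. (2018). A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. \emph{Probab. Theory Related Fields} 170, 821--845.
\item Zhang, Y. and Xie, Q. (2026). Wasserstein-$p$ central limit theorem rates: from local dependence to Markov chains. arXiv:2601.08184.
\end{list}

\end{document}
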